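# The Stokes phenomenon is one dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic holonomic $\mathcal D$-module can be built from regular holonomic $\mathcal D$-modules and holonomic $\mathcal D$-modules on the affine line, using direct images, inverse images, tensor products, subquotients and extensions.

**Contents.** 1. Introduction. 2. Symmetries of Stokes data. 3. Kernels. 4. Degeneration to Higgs sheaves. 5. Averaging. 6. Minimal kernels. Appendix A. Negligible modules.

## 1. Introduction

A linear differential equation on a complex curve is determined by its monodromy and by the Stokes filtrations at its poles. After the resolution of turning points of Kedlaya and Mochizuki [Ked1, Moc1], the same holds for flat bundles in any dimension. Porta and Teyssier [PT1] reformulated these data as *Stokes functors*, and deduced in [PT2] that they form a locally geometric derived stack.

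These results classify irregular flat bundles without telling where they come from. On a curve, Stokes matrices can be prescribed almost freely. In higher dimension they must be compatible along all exit paths of a stratified space, which is a strong constraint. The standard examples are pull-backs from curves, exponential integrals and Fourier transforms, and they are made out of regular systems and of equations in one variable. We show that there is no other source of Stokes data.

**Definition 1.1.** A *class* is the choice of a Serre subcategory of holonomic $\mathcal D_X$-modules for every smooth complex variety $X$, stable under the cohomology modules of direct images, inverse images and tensor products. We denote by $\mathscr E$ the class generated by the regular holonomic modules and by $e^t$ on $\mathbb A^1$. We denote by $\mathscr C$ the class generated by the regular holonomic modules and by all holonomic modules on $\mathbb A^1$.

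**Theorem 1.2** (Corollary 6.2.2). *Every algebraic holonomic $\mathcal D$-module belongs to $\mathscr C$.*

The exponential alone is not enough (Example 2.3.2). Theorem 1.2 follows from a more precise statement. A *constituent* of a holonomic complex is a simple subquotient of one of its cohomology modules.

**Theorem 1.3** (Theorem 6.2.1). *Let $\bar X$ be a smooth projective variety of dimension at least $2$, and let $D\ne\emptyset$ be a simple normal crossing divisor. Let $E$ be a simple flat bundle on $X=\bar X\setminus D$ with unramified good formal structure. There exist a smooth curve $\bar C\subset\bar X$, an integer $N\geq0$ and a simple module $K\in\mathscr E$ on $X\times C^N$, where $C=\bar C\cap X$, with the following property. Write*
$$X\times C^N\xrightarrow{\ j\ }X\times\bar C^N\xrightarrow{\ p\ }X .$$
*Then $E$ is a constituent of $p_*M$ for some constituent $M$ of $j_*\big(K\otimes(E^\vee|_C)^{\boxtimes N}\big)$.*

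Let us compare with earlier work. Hu and Teyssier [HT] proved that flat bundles of bounded rank and irregularity are *recognized* by a hyperplane section, and Mochizuki [Moc4] proved that they form a bounded family. Theorem 1.3 *reconstructs* a flat bundle from a curve by an integral transform. In rank two, a structure theorem is due to Loray, Pereira and Touzet [LPT]: away from degenerate cases, an irregular $\mathfrak{sl}_2$-connection is projectively a pull-back from a curve. In higher rank pull-backs do not suffice, and direct images are needed, as in Simpson's construction of families of local systems [Sim1]. To our knowledge, no structure theorem was available in arbitrary rank. The proof has two steps.

### Averaging

We put $E$ in a maximal family $\mathcal S$ of flat bundles with fixed formal type. We then take the coherent cohomology over $\mathcal S$ of a box power of the universal bundle. This is a $\mathcal D$-module on $X\times C^N$, and Deligne's symmetric power argument (see [Dri]) shows that it transforms $(E^\vee|_C)^{\boxtimes N}$ into $E$. The difficulty is to extract a holonomic module from it. For this we degenerate $\mathcal S$ to a Hitchin system, where twisting by local systems on the spectral variety forces most of the cohomology to vanish.

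Integrals of this kind over moduli of connections on curves go back to Arinkin [Ari1], and are related to the multiplication kernels of Kontsevich and Odesskii [KO]. The vanishing mechanism is that of the Fourier–Mukai transform, as used in [Ari2].

### Rigidification

We next choose a kernel that is as small as possible. It cannot move in a family, since a family has a degenerate member which yields a smaller kernel. On the other hand, Stokes data depend only on the order relations between exponents, so one may multiply all exponents by $\sigma>0$. Rigidity forces the rescaled kernel to depend algebraically on $\sigma$, and this makes it a Laplace transform of a regular module. The last implication is analogous to Mochizuki's description of rescalable twistor modules [Moc3].

We obtain no bound on $N$, and we do not claim that the regular modules which appear are of geometric origin.

**Linear overview.** In §2 we recall the symmetries of Stokes data and prove a criterion for belonging to $\mathscr E$ (Proposition 2.3.1). In §3 we specialize kernels. In §4 we construct the family $\mathcal S$ and a group acting on its Hitchin fibres. The averaging is carried out in §5, whose outcome is Theorem 5.3.3, and the rigidification in §6. Appendix A collects the facts on the Weyl algebra used in §5.

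## 2. Symmetries of Stokes data

### 2.1. Good formal structure

Let $\bar X$ be a smooth connected projective variety, $D$ a simple normal crossing divisor and $X=\bar X\setminus D$.

**Recollection 2.1.1.** We call a flat bundle on $X$ *good* if it has unramified good formal structure along $D$. It then has a locally free lattice $\mathcal E$ on $\bar X$ whose completion at each $x\in D$ is a direct sum of $\nabla$-stable submodules $\mathcal E_\varphi$ on which $\nabla-d\varphi$ is logarithmic. Here $\varphi$ runs through a good set $Q_x\subset\mathcal O(*D)/\mathcal O$ of *exponents*. In particular, the difference of two distinct exponents is a unit times a monomial $z^{-m}$.

The lattice is unique if the eigenvalues of the residues have real part in $[0,1)$. It is then the *Deligne–Malgrange lattice*. By [Ked1, Moc1], every flat bundle becomes good after shrinking the variety, passing to a finite étale cover and choosing a suitable compactification. Good flat bundles are equivalent to Stokes filtered local systems [Moc1, Chapter 4].

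**Lemma 2.1.2.** *Let $\bar C\subset\bar X$ be a smooth curve transversal to $D$ and meeting each component of $D$, such that $\pi_1(C)\to\pi_1(X)$ is onto. On good flat bundles with exponents in $Q$, restriction to $C$ is fully faithful and preserves simplicity.*

*Proof.* A morphism or a subobject over $C$ extends uniquely to $X$ at the level of local systems. Let $D_i^\circ$ be a component of $D$ with the crossings removed. It is connected, and the Stokes data on the discs transversal to it form a locally constant family. Compatibility with the Stokes filtrations on one disc therefore implies compatibility on all of them. We obtain a meromorphic morphism or subbundle outside the crossings, and it extends by Hartogs' theorem. ∎

### 2.2. Rescaling and conjugation

**Recollection 2.2.1.** The enhanced solution functor identifies holonomic complexes with algebraic $\mathbb C$-constructible enhanced ind-sheaves, compatibly with the six operations and the $t$-structures [DK, Moc2, Ito]. These sheaves live on $X\times\mathbb R$. Constructibility is defined by local normal forms, so it is preserved by the dilations of $\mathbb R$ and by the automorphisms of the coefficient field. We obtain three kinds of exact equivalences commuting with the six operations.

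1. The *rescaling* $T_\sigma$, for $\sigma>0$. It keeps the Stokes filtered local system of a good flat bundle and multiplies the exponents by $\sigma$.
2. The *Betti conjugation* by $\gamma\in\operatorname{Aut}(\mathbb C)$. It keeps the exponents and applies $\gamma$ to the Stokes data.
3. The *de Rham conjugation* by $\gamma$, which is base change of varieties and modules along $\gamma$. Plain "conjugation" will mean this one.

All three preserve $\mathscr E$ and $\mathscr C$. If $T_\sigma M\simeq M$ for some $\sigma\neq1$, then $M$ is regular. Indeed, the exponents of a restriction of $M$ to a curve form a finite set stable under multiplication by $\sigma$.

**Recollection 2.2.2.** Let $E$ be good, with Deligne–Malgrange lattice $\mathcal E$. We use two holomorphic families constructed by Mochizuki.

1. There is a meromorphic flat bundle on $\bar X\times\{\operatorname{Re}u>0\}$, with exponents $u\varphi$, whose slice at $u>0$ is $T_uE$. The Deligne–Malgrange lattices of the slices form a vector bundle [Moc1, §4.5].
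2. Assume that $E$ is simple and that its residues have real eigenvalues $\beta$. Then there is a vector bundle on $\bar X\times\mathbb C_\lambda$ with a relative integrable $\lambda$-connection $\mathbb D$, equal to $(\mathcal E,\nabla)$ at $\lambda=1$. Formally along $D$ it is a sum of blocks on which $\mathbb D-d\varphi$ is logarithmic, with residue eigenvalues $\lambda\beta$.

The family (2) is the prolongation $\mathcal{QE}$ of [Moc1, Chapter 11], applied to the harmonic bundle that [Moc1, Chapter 16] attaches to $T_2E$ with its Deligne–Malgrange filtration. As the $\beta$ are real, the Higgs residues have zero eigenvalues, so that the parabolic weights do not depend on $\lambda$.

The next argument is borrowed from Simpson [Sim2].

**Lemma 2.2.3.** *A good flat bundle can be transformed by Betti and de Rham conjugations into one whose residues have real eigenvalues.*

*Proof.* List the eigenvalues as a vector of $\mathbb C^l$, defined modulo $\mathbb Z^l$. Let $\mathsf V\subset\mathbb C^l$ be the set of all vectors obtained by conjugations. Both $\mathsf V$ and $\exp(2\pi i\mathsf V)$ are stable under $\operatorname{Aut}(\mathbb C)$. Among the $\overline{\mathbb Q}$-Zariski closures of points of $\mathsf V$, let $Z$ have maximal dimension. Let $Z'$ be the $\overline{\mathbb Q}$-Zariski closure of $\exp(2\pi iZ)$.

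A very general point of $Z$ lies in $\mathsf V$, and its exponential is generic in $Z'$. Hence all generic points of $Z'$ lie in $\exp(2\pi i\mathsf V)$, and $\dim Z'\le\dim Z$. By [Ax], $Z$ is a translate of a rational linear subspace. An integral linear form which is constant on $Z$ takes a value $\beta$ such that $\beta$ and $e^{2\pi i\beta}$ are algebraic, so $\beta\in\mathbb Q$ by Gelfond–Schneider. Thus $Z$ is a rational affine subspace. It has a real point generic over $\overline{\mathbb Q}$, and this point lies in $\mathsf V$. ∎

### 2.3. Algebraic rescaling

**Proposition 2.3.1.** *Let $k\subset\mathbb C$ be countable and algebraically closed, let $Z$ be a smooth connected variety over $k$, and let $K$ be a simple flat bundle on $Z_{\mathbb C}$. If $T_\sigma K$ is defined over $\overline{k(\sigma)}$ for uncountably many $\sigma>0$, then $K\in\mathscr E$.*

*Proof.* We may enlarge $k$, shrink $Z$, pass to a finite étale cover and take a simple summand. So assume that $K$ is good.

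There are only countably many flat bundles on $Z$ over $\overline{k(t)}$. One of them, say $\mathcal K$, therefore gives $T_\sigma K$ by an embedding $t\mapsto\sigma$ for uncountably many $\sigma$. Its field of moduli over $k(t)$ is the function field of a smooth projective curve $U$. Since $\mathcal K$ is simple, it descends to $k(U)$ by Tsen's theorem. We get a family $\mathcal K_u$ over a dense open subset of $U$ such that
$$\mathcal K_u\not\simeq\mathcal K_{u'}\quad\text{if } u\neq u' \text{ and } t(u)=t(u')\notin k. \tag{$*$}$$

Choose a disc $\Delta\subset U(\mathbb C)$, with coordinate $t$, containing uncountably many $u$ such that $\mathcal K_u\simeq T_{t(u)}K$. Compare $\mathcal K$ over $\Delta$ with the family of Recollection 2.2.2-(1). The existence of a nonzero horizontal map with poles of order at most $l$ is a closed analytic condition on $u$. For some $l$ it therefore holds on all of $\Delta$. By generic base change, the two families are isomorphic over a smaller disc meeting the real axis.

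The second family is isomonodromic. Hence the Kodaira–Spencer class of $\mathcal K$ in $H^1_{\mathrm{dR}}(Z,\operatorname{End}\mathcal K_u)$ vanishes at a point $u$ generic over $k$. So $\mathcal K$ extends to a flat bundle on $Z\times U^\circ$, with $U^\circ\subset U$ open and dense.

Fix $\sigma\neq1$ close to $1$. Let $U'$ be the component of $\{t(u')=\sigma t(u)\}\subset U\times U$ meeting $\Delta\times\Delta$. The flat bundles $\mathrm{pr}_1^*T_\sigma\mathcal K$ and $\mathrm{pr}_2^*\mathcal K$ have isomorphic simple slices at infinitely many points of $U'$. By generic base change for the direct image of their $\mathcal Hom$, they differ over a dense open subset of $U'$ by a rank one factor pulled back from $U'$. By $(*)$, both projections $U'\to U$ are then birational. Thus $U'$ is the graph of an automorphism $g$ with $t\circ g=\sigma t$.

The rank one factor cancels in $\mathcal K_2=\mathcal K\boxtimes_U\mathcal K^\vee$, so $T_\sigma\mathcal K_2\simeq g^*\mathcal K_2$. Let $M$ be the minimal extension of $t_*\mathcal K_2$ to $Z^2\times\mathbb A^1$. Then $T_\sigma M$ is the pull-back of $M$ by $t\mapsto\sigma t$. The same holds for $e^{-ts}$. Hence the Fourier transform of $M$ in the variable $t$ is fixed by $T_\sigma$, and is regular. By Fourier inversion, $M\in\mathscr E$. Restricting $M$, we find that $T_\tau K\in\mathscr E$ for some $\tau>0$. ∎

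**Example 2.3.2.** Conversely, for a simple $M\in\mathscr E$ there is a countable $k$ such that every $T_\sigma M$ is defined over $\overline{k(\sigma)}$. Indeed, this holds for the generators and passes to constituents of the operations. Now let $L=(\mathcal O,d+\wp(z)dz)$ on a punctured elliptic curve $A$. Then $T_\sigma L$ is the twist of $d+\sigma\wp\,dz$ by the regular connection with the monodromy of $d+(1-\sigma)\wp\,dz$. Its lattice runs through a nonconstant one-parameter subgroup of $\operatorname{Pic}^0(A)$, because $[\wp\,dz]\neq0$ in $H^1(A,\mathcal O)$. This is not algebraic in $\sigma$, so $L\notin\mathscr E$.

## 3. Kernels

### 3.1. Reduction of holonomic modules

Put $\mathfrak o=\mathbb C[[\pi]]$ and $L=\mathbb C((\pi))$.

**Recollection 3.1.1.** Let $Z$ be a smooth complex variety and $M$ a holonomic module on $Z_L$. Choose a coherent $\mathcal D_{Z_{\mathfrak o}/\mathfrak o}$-lattice $\mathcal M\subset M$. Then $\mathcal M/\pi$ is holonomic, as one sees on the Bernstein filtration. Its class $\operatorname{red}M$ in the Grothendieck group is effective, additive in $M$, independent of $\mathcal M$, and unchanged by finite extensions of $L$.

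If $p$ is proper, then $H^ip_*\mathcal M$ is coherent and $(H^ip_*\mathcal M)/\pi$ embeds in $H^ip_*(\mathcal M/\pi)$. Hence every constituent of $\operatorname{red}H^ip_*M$ is a constituent of $p_*M'$, for some constituent $M'$ of $\operatorname{red}M$.

The generic rank of $\operatorname{red}M$ is at most that of $M$. In case of equality, $\mathcal M$ is finite free at the generic point of the special fibre. Indeed, a torsion-free module of rank $r$ over a discrete valuation ring has a reduction of dimension at most $r$, with equality only if it is free.

### 3.2. Specialization of kernels

Let $\bar C\subset\bar X$ be a smooth curve such that $C=\bar C\cap X$ is affine. Let $j$ and $p$ be as in Theorem 1.3. For a holonomic module $K$ on $X\times C^N$ and a flat bundle $F$ on $C$, put $K\star F=j_*(K\otimes F^{\boxtimes N})$.

**Definition 3.2.1.** We say that $K$ *produces* a simple flat bundle $E$ on $X$ if $E$ is a constituent of $p_*M$ for some constituent $M$ of $K\star E^\vee|_C$. A *kernel* is a simple holonomic module on some $X\times C^N$. Its *size* is the triple
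$$(N,\ \text{dimension of the support},\ \text{generic rank on the support}),$$
and sizes are ordered lexicographically.

Over other fields of characteristic zero, constituents are taken over an algebraic closure. The relation "$K$ produces $E$" is invariant under field extensions and under the symmetries of Recollection 2.2.1. If $K$ produces $E$, so does one of its constituents.

A *formal type* is a finite list of connections $e^{\varphi}z^\beta$, with complex coefficients, at each puncture of $C$. A relative flat bundle on $C_{\mathfrak o}$ *has this type* if at each puncture its pull-back to $\mathfrak o[[z]][1/z]$ is a successive extension of the members of the list.

**Lemma 3.2.2.** *Fix a formal type and a holonomic module $K$ on $(X\times C^N)_L$. Let $E$ be a relative flat bundle on $X_{\mathfrak o}$ with simple closed fibre $E_0$. Assume that $E^\vee|_C$ has the given type and that $K$ produces $E_L$.*

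1. *$E_0$ is produced by a member of a finite set of kernels depending only on $K$ and on the type. This set consists of the constituents of $\operatorname{red}K$ and of kernels with fewer than $N$ curve factors.*
2. *If $K$ is defined over $\mathbb C$, then $K$ produces $E_0$.*

*Proof.* Put $F=E^\vee|_C$. By Recollection 3.1.1, $E_0$ is a constituent of $p_*M$ for some constituent $M$ of $\operatorname{red}(K\star F_L)$.

A stratum $c$ of $X\times\bar C^N$ is given by a set $I$ of indices and a puncture for each $i\in I$. It is isomorphic to $X\times C^{N-|I|}$. Let $\Phi_c$ be the composite, in a fixed order, of the unipotent vanishing cycle functors along the local parameters $z_i$, $i\in I$, followed by restriction to the stratum. This functor is exact, and it is plain restriction on modules supported on the closure of the stratum. For $i\in I$, let $F_i$ be the direct sum of the connections listed at the corresponding puncture. We claim that
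$$\Phi_c\operatorname{red}(K\star F_L)=K_c\otimes F_0^{\boxtimes(N-|I|)},\qquad\text{where } K_c=\Phi_c\operatorname{red}\,j_*\big(K\otimes\boxtimes_{i\in I}F_i\big). \tag{3.2.3}$$

Near the stratum, the factors with $i\notin I$ are flat bundles over $\mathfrak o$, so tensoring with them commutes with $\operatorname{red}$ and with $\Phi_c$. For the other factors, make the flat base change to $\mathfrak o[[z_i:i\in I]]$. The ring of differential operators remains noetherian, and $F$ becomes a successive extension of the summands of $F_i$. Hence replacing $F$ by the $F_i$ does not change the class of the completed reduction, in the Grothendieck group of the Serre subcategory generated by completions of holonomic modules. The existence of Bernstein polynomials passes to subquotients and extensions. The graded pieces of the $V$-filtration are exact and are unchanged by completion along the divisor. So $\Phi_c$ extends to this Grothendieck group, one variable at a time. This proves (3.2.3).

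Let $c$ be the stratum containing the generic point of the support of $M$. By (3.2.3), $M$ is the minimal extension of a constituent of $K_c\otimes F_0^{\boxtimes(N-|I|)}$. So a constituent of $K_c$ produces $E_0$, which proves (1).

If $K$ is defined over $\mathbb C$, apply (3.2.3) both to $F$ and to the constant family $F_0$. The classes $\operatorname{red}(K\star F_L)$ and $[K\star F_0]$ have the same image under every $\Phi_c$. By induction on $|I|$, they have the same constituents on each stratum. This proves (2). ∎

## 4. Degeneration to Higgs sheaves

From now on $\dim X\ge2$ and $D\ne\emptyset$. We fix a simple good flat bundle $E$ of rank $r$, with exponents $Q$ and with residue eigenvalues in a finite set $\mathsf R\subset[0,1)$. Let $k\subset\mathbb C$ be a countable algebraically closed field of definition for $\bar X$, $D$, $Q$ and $\mathsf R$. Choose a divisor $\mathbf D\geq D$ with support $D$ such that every $d\varphi$ is a section of $\Omega^1(\mathbf D)$.

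### 4.1. Admissible connections

Let $\mathcal M$ be the stack over $\operatorname{Spec}k[\hbar]$ of torsion-free sheaves $\mathcal E$ of rank $r$ on $\bar X$ with an integrable $\hbar$-connection $\nabla\colon\mathcal E\to\mathcal E\otimes\Omega^1(\mathbf D)$. At $\hbar=0$ we write $\theta$ for $\nabla$.

**Recollection 4.1.1.** The Gieseker semistable objects with a fixed Hilbert polynomial form a quotient stack with a quasi-projective good moduli space [Sim3, I, Theorem 4.7]. Langton's theorem holds: a family over a discrete valuation ring with semistable generic fibre can be modified along the closed fibre so as to become semistable [Lan, §5]. At $\hbar=0$, the characteristic polynomial of $\theta$ is a proper map $h$ from the moduli space to
$$\mathbb B=\bigoplus_{i=1}^r H^0\big(\bar X,\operatorname{Sym}^i(\Omega^1(\mathbf D))\big),$$
by the proof of [Sim3, II, Theorem 6.11]. The same facts hold on a curve.

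**Definition 4.1.2.** A point of $\mathcal M$ is *admissible* if $\hbar\ne0$, the sheaf $\mathcal E$ is locally free, and the following holds at each generic point of $D$. After an extension of the residue field, the completion of $\mathcal E$ is a sum of $\nabla$-stable blocks on which $\nabla-d\varphi$ is logarithmic for some $\varphi\in Q$, with residue eigenvalues in $\hbar\mathsf R$.

We identify an admissible point with the flat bundle $(\mathcal E|_X,\hbar^{-1}\nabla)$.

**Lemma 4.1.3.** *Let $R$ be a reduced complete noetherian local $\mathbb C$-algebra with residue field $\mathbb C$. Let $\mathcal E\in\mathcal M(R)$ be admissible at the generic points of $R$. Then the completion of $\mathcal E$ at every $x\in D(\mathbb C)$ is a sum of $\nabla$-stable blocks $\mathcal E_\varphi$, $\varphi\in Q_x$, on which $\nabla-d\varphi$ is logarithmic with residue eigenvalues in $\hbar\mathsf R$.*

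*Proof.* For every monomial $z^m$ in the equations of $D$, the sheaf $\mathcal E/z^m\mathcal E$ is flat over $R$. Its associated points are thus generic points of $D_R$, and this persists after completion. So pole orders and polynomial identities along $D$ can be checked at these generic points.

We argue by level induction. Let $\mathcal E'$ be a stable summand of the completion whose exponents at the generic points of $D_R$ come from a subset $Q'\subset Q_x$. If $Q'$ is a singleton we are done. Otherwise pick $\varphi_0\in Q'$, and let $z^{-m}$ be the largest pole among the $\varphi-\varphi_0$. Then $z^m(\nabla-d\varphi_0)$ is logarithmic on $\mathcal E'$. Choose $i$ with $m_i>0$ and put
$$\delta=z^m(\nabla-d\varphi_0)_{z_i\partial_i},\qquad \varepsilon_\varphi=z^mz_i\partial_i(\varphi-\varphi_0).$$

Whenever $m_j>0$, the operator $\delta$ acts modulo $z_j$ on the generic $\varphi$-block by the function $\varepsilon_\varphi$. So its eigenvalues on the closed fibre are among the numbers $\varepsilon_\varphi(x)$, which are not all equal. The operator $\operatorname{ad}\delta$ is topologically nilpotent on functions and on the components of $z^m(\nabla-d\varphi_0)$. Hence the generalized eigenspaces of $\delta$ on the finite length quotients of $\mathcal E'$ give a $\nabla$-stable decomposition. Each summand involves a proper subset of $Q'$, and we conclude by induction. ∎

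In particular, an admissible complex point is a good flat bundle with exponents in $Q/\hbar$, together with its Deligne–Malgrange lattice. Moreover, a locally free specialization of an admissible point with $\hbar\neq0$ is admissible.

### 4.2. A maximal family

**Construction 4.2.1.** Fix $\tau>0$ transcendental over $k$. Then $T_\tau E$ is an admissible point with $\hbar=1/\tau$. Recollection 2.2.2-(2) puts it in a holomorphic family, with $\hbar=\lambda/\tau$, which is admissible for $\lambda\ne0$.

A holomorphic family over a connected Riemann surface maps locally to an atlas of $\mathcal M$. By the identity principle, all but countably many of its members lie over a single point of $\mathcal M$, and this point specializes to all the members. We can therefore choose an admissible point $s$ of $\mathcal M$ which

* specializes to $T_\tau E$ and to a point with $\hbar=0$;
* has no admissible generization other than itself.

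The flat bundle at $s$ is geometrically simple, since a subbundle would specialize. Hence $s$ is stable. Let $\mathcal S_X$ be its closure in the semistable locus, with the reduced structure. By Langton's theorem, its fibre at $\hbar=0$ is nonempty. Let $B$ be an irreducible component of the image of this fibre in $\mathbb B$.

Applying maximality to the family of Recollection 2.2.2-(1), we get:

**Observation 4.2.2.** If $E'$ is a complex point over $s$, then every $T_\sigma E'$ is a point of $\mathcal S_X$.

**Construction 4.2.3.** Let $\bar C\subset\bar X$ be a general complete intersection curve of large degree, defined over $k$. We may assume that:

1. Lemma 2.1.2 applies;
2. restriction to $\bar C$ is injective on $\mathbb B$;
3. for generic $b\in B$, the distinct roots of $b$ restrict to distinct $1$-forms at the generic point of $C$.

Indeed, these conditions are open, and (2) and (3) hold as soon as $\bar C$ is tangent to finitely many suitable vectors.

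Put $O=k[\hbar]_{(\hbar)}$. Let $\mathcal S$ be the closure of $(s,s|_{\bar C})$ in the product over $O$ of the semistable stacks of $\bar X$ and $\bar C$. Let $S$ be its good moduli space, and let $\mathcal E$ and $\mathcal F$ be the two universal sheaves. Note that $\mathcal F$ is locally free. The subscript $0$ denotes the fibre at $\hbar=0$.

**Lemma 4.2.4.** *On $\mathcal S_0$, the characteristic polynomial of $\mathcal F$ is pointwise the restriction of that of $\mathcal E$. Moreover, let $A$ be a discrete valuation ring dominating $O$, whose generic point maps to the generic point of $\mathcal S$. Suppose that $\mathcal F$ has a $\nabla$-stable lattice at the generic point of the closed fibre of $C_A$. Then, after a finite extension, the map extends to $\operatorname{Spec}A\to\mathcal S$.*

*Proof.* Consider any family in $\mathcal M$ over a discrete valuation ring, with $\hbar$ nonzero and in the maximal ideal. Its completion at a closed point of $C$ splits according to the eigenvalues of $\theta$, and the ranks of the summands are the multiplicities. Restrict to $C$ and divide by torsion. We get a lattice whose reduction has the restricted characteristic polynomial. That polynomial does not depend on the lattice, which gives the first assertion.

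For the second, let $\partial_i$ be commuting vector fields forming a basis at the generic point of $X$. By the cyclic vector lemma and the Christol–Dwork theorem [Ked2, Chapter 6], there is a nonzero $t$ in a finite extension of $A$ with two properties. Each $t\nabla_{\partial_i}$ preserves some lattice at the generic point of the closed fibre of $X_A$. Either $t=1$, or one of these operators has a non-nilpotent reduction.

Since the operators commute, they preserve a common lattice. Together with the generic fibre of $\mathcal E$, it defines a reflexive sheaf on $\bar X_A$ with a $t\hbar$-connection. If $t$ is not a unit, its reduction gives a nonzero point of $\mathbb B$. The restriction of this point to $\bar C$ is zero by the assumption on $\mathcal F$, contradicting Construction 4.2.3-(2). So $t$ is a unit, and Langton's theorem on $\bar X$ and $\bar C$ concludes. ∎

By Langton's theorem on $\bar C$, the variety $B$ is also a component of $h(S_0)$.

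### 4.3. Spectral varieties

Let $b\in B(\mathbb C)$ be generic over $k$. The usual spectral variety in the total space of $\Omega^1(\mathbf D)$ glues too many sheets along $D$. We use a finer one.

**Construction 4.3.1.** Near $x\in D$, take one copy of $T^*\bar X(\log D)$ for each $\varphi\in Q_x$, attached to $T^*X$ by the translation $\xi\mapsto\xi+d\varphi$. Identify two copies over the open set where their exponents agree. Let $\Sigma$ be the closure, in the resulting space, of the reduced spectral variety of $b$ in $T^*X$.

By Lemma 4.1.3, $\Sigma$ is locally over $\bar X$ the disjoint union of the spectral varieties of the logarithmic Higgs fields $\theta-d\varphi$ on the blocks. In particular it is finite over $\bar X$. The points of $\Sigma$ over $x$ index the finest spectral decomposition of $\mathcal E$ at $x$.

Consider a family in $\mathcal S_{\mathbb C}$ over an Artin local ring, with closed point over $b$. The operators in the proof of Lemma 4.1.3 are then linear modulo a nilpotent ideal, and so are the components of $\nabla-d\varphi$. Their spectral projectors $\frac1{2\pi i}\oint(\zeta-\delta)^{-1}d\zeta$ are therefore defined on analytic neighbourhoods. Thus $\mathcal E^{\mathrm{an}}$, with its connection, is canonically the direct image of a sheaf on $\Sigma$. If $\hbar=0$, it is a coherent module over an infinitesimal thickening of $\Sigma$.

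The same holds for $\mathcal F$ and the ordinary reduced spectral curve $\Sigma_C$ over $\bar C$. Write $\Sigma_i$ for the components of $\Sigma_C$, $m_i$ for their multiplicities in $b$, and $\widetilde C$ for the normalization. By Construction 4.2.3-(3), the maps $\widetilde C\to\Sigma|_{\bar C}\to\Sigma_C$ are bijective outside finite sets. Put
$$H=\operatorname{Im}\big(H^1(\Sigma,\mathbb Q)\to H^1(\widetilde C,\mathbb Q)\big).$$

**Lemma 4.3.2.** *For very general $b$, the space $H\otimes\mathbb C$ contains $\dim B$ linearly independent holomorphic forms.*

*Proof.* Let $\omega$ be the tautological form on $\Sigma\cap T^*X$. Near a point of $\Sigma$ we have $\omega=d\varphi+\omega'$, where
$$\omega'=\sum_i a_i\frac{dz_i}{z_i}+\sum_j a_j\,dz_j$$
and the coefficients are holomorphic on $\Sigma$. The residues are nilpotent because $\hbar=0$, so $a_i$ vanishes where $z_i$ does.

Let $\mu\colon\widetilde\Sigma\to\Sigma$ be a resolution with normal crossing boundary. Then $\mu^*\omega'$ is holomorphic. Its pull-back to a disc in $\widetilde\Sigma$ depends only on the composite map to $\Sigma$, since $a_i\,dz_i/z_i$ vanishes on a disc lying over $z_i=0$. The form $d\omega$ is holomorphic on the projective variety $\widetilde\Sigma$ and exact on a dense Zariski open subset. By Hodge theory it is zero.

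So $\mu^*\omega'$ is closed and vanishes on the fibres of $\mu$. Near a fibre, it has a primitive $g$ vanishing on that fibre. The two pull-backs of $g$ to $\widetilde\Sigma\times_\Sigma\widetilde\Sigma$ differ by a locally constant function, so $g$ descends to a continuous function on $\Sigma$. The local primitives $\varphi+g$ of $\omega$ differ by constants and define a class in $H^1(\Sigma,\mathbb C)$. Its image in $H^1(\widetilde C,\mathbb C)$ is the class $[\omega]$ of a differential of the second kind. Hence $[\omega]\in H\otimes\mathbb C$.

Now let $b$ vary in a ball of $B$ over which the curves $\widetilde C$ form a smooth family. For each rational subspace of $H^1(\widetilde C)$, the condition that it contain $[\omega]$ is closed and analytic. For very general $b$, every rational subspace containing $[\omega]$ therefore contains all its Gauss–Manin derivatives.

On the total space of the family, $\omega$ is locally the sum of $d\varphi$ and a holomorphic form, so $d\omega$ is holomorphic. The derivative of $[\omega]$ along $\dot b\in T_bB$ is represented by the contraction of $d\omega$ with a local lift of $\dot b$. This is a holomorphic form on $\widetilde C$. Generically it is the derivative of the roots of $b|_C$, which is nonzero for $\dot b\ne0$ by Construction 4.2.3-(2). ∎

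### 4.4. Twisting

Let $\mathcal S^{(l)}\subset\mathcal S_{0,\mathbb C}$ be the preimage of the $l$-th infinitesimal neighbourhood of $b$. Over it, $\mathcal E$ and $\mathcal F$ are modules over fixed projective thickenings of $\Sigma$ and $\Sigma_C$. Fix $c_0\in C(k)$. We write $\det\mathcal E_{c_0}$ for the determinant of the derived fibre of $\mathcal E$ at $c_0$.

**Proposition 4.4.1.** *There is a connected commutative algebraic group $\Pi$, parametrizing pairs of line bundles on these thickenings, which acts on $\mathcal S^{(l)}$ by tensor product. The bundles $\det\mathcal E_{c_0}$ and $\mathcal F_{c_0}$ are equivariant. The image $J$ of $\Pi$ in $\operatorname{Pic}^0(\widetilde C)$ satisfies $H\subset H_1(J,\mathbb Q)$.*

*Proof.* Rigidify line bundles along finite subschemes which contain the fibres over $c_0$ and are large enough to kill all automorphisms. Let $\mathrm P$ be the identity component of the product of the two rigidified Picard schemes. Tensoring by $\mathrm P$ preserves characteristic polynomials and the Hilbert polynomials of saturated Higgs subsheaves, hence semistability. It preserves $\mathcal F_{c_0}$. It also preserves $\det\mathcal E_{c_0}$, because a unit congruent to $1$ modulo the ideal of $c_0$ acts on the Koszul complex by a map homotopic to the identity.

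Let $\Pi$ be the identity component of the closed subgroup of $\mathrm P$ preserving $\mathcal S^{(l)}$. Let $\gamma\in H^1(\Sigma,\mathbb C)$. Since $\Sigma|_{\bar C}\to\Sigma_C$ is bijective outside a finite set, some $\gamma_C\in H^1(\Sigma_C,\mathbb C)$ has the same pull-back to $\Sigma|_{\bar C}$ as $\gamma$. It suffices to show that the formal subgroup $\exp(\epsilon(\gamma,\gamma_C))$ of $\mathrm P$ lies in $\Pi$.

Let $R$ be the complete local ring of an atlas of $\mathcal S_{\mathbb C}$ at a closed point over $b$. It is reduced, and its generic points lie over $s$. Over each Artin quotient of $R[[\epsilon]]$, twist $\mathcal E$ and $\mathcal F$ by the local systems with monodromy $\exp(\epsilon\gamma)$ and $\exp(\epsilon\gamma_C)$. This makes sense by Construction 4.3.1, and it respects the connections. By GAGA and Grothendieck's existence theorem, we get deformations $\mathcal E'$ and $\mathcal F'$ over $R[[\epsilon]]$.

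The completions of $\mathcal E'$ at closed points are those of the trivial deformation. By faithful flatness, $\mathcal E'$ is admissible at the generic points of $R[[\epsilon]]$. These points generize $s$, so they lie over $s$ by maximality.

Choose a horizontal map $\mathcal E|_{\bar C}\to\mathcal F$ over $R$ which is an isomorphism over the generic points. It respects the spectral decompositions, so it twists to a map $\mathcal E'|_{\bar C}\to\mathcal F'$ with the same property. Thus $(\mathcal E',\mathcal F')$ is a family in $\mathcal S$. Restricting to $\mathcal S^{(l)}$ finishes the proof. ∎

## 5. Averaging

Put $k_1=k(X^r)$ and $O_1=k_1[\hbar]_{(\hbar)}$, and extend scalars from $O$ to $O_1$ without changing notation. Embed $k_1$ in $\mathbb C$ over $k$, and take $b$ generic over $k_1$ and as in Lemma 4.3.2. Let $\bar S$ be a projective closure of $S$.

We have no control over the boundary of $S$, nor over the special Hitchin fibres. We therefore add auxiliary variables which single out the fibre over $b$.

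### 5.1. An auxiliary module

**Construction 5.1.1.** Let $V\subset\mathcal O(C)$ be the space of polynomials of degree at most $r+1$ in a closed affine embedding of $C$. For $m\le r$, the map
$$\operatorname{Sym}^mC\to V^*,\qquad \textstyle\sum y_i\mapsto\sum\operatorname{ev}_{y_i},$$
is finite and injective. Choose $f_0\in\mathcal O(C)$ whose pole at each puncture has order larger than those of $V$ and of $\mathbf D$. Put $f_v=f_0+v$ for $v\in V$.

Let $\mathsf D$ be the algebra generated by $\mathcal O(C)$ and $\hbar T_C$. For a $\mathsf D$-module $M$, put
$$W(M)=\operatorname{coker}\big(\nabla+df_v\colon M\otimes\mathcal O(V)\to M\otimes\Omega^1_C\otimes\mathcal O(V)\big).$$
It has an integrable $\hbar$-connection along $V$, where $g\in V$ acts by $\hbar\partial_g+g$.

For $M=\Gamma(C,\mathcal F)$, the operator $\nabla+df_v$ is bijective on the graded pieces of the pole order filtration. Hence $W=W(\mathcal F)$ is a vector bundle on $\mathcal S\times V$, compatible with base change. At $\hbar=0$ it is $\operatorname{coker}(\theta+df_v)$. The eigenvalues of its Higgs field are then the $\operatorname{ev}_y$, where $y$ is a zero of $\det(\theta+df_v)$.

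**Construction 5.1.2.** Over a finite extension of the function field of $S$, pick a nonzero section $u$ of $\mathcal F$ on $C$ and a nonzero operator $P$ of order at most $r$ killing $u$. By Lemma 2.1.2, $u$ generates $\mathcal F$ as a $\mathsf D$-module.

The coefficients of $P$ define a rational map to a projective space. Resolving it gives an alteration $\bar S'\to\bar S$ on which $P$ is locally defined up to a unit and vanishes nowhere. At a point $z\in\bar S'_0$, the operator $P$ becomes a nonzero function $P_z$ on $T^*C$ of degree at most $r$ along the fibres. The $P_z$ lie in a fixed finite dimensional space.

Suppose that $P_z$ vanishes to order $e<m_i$ along $\Sigma_i$. Its leading coefficient is then a nonzero section of the $e$-th power of the conormal bundle of the smooth locus. It lies in a fixed finite dimensional space, so it has a bounded number of zeros. Choose an integer $\nu$ larger than all these bounds, and larger than twice the genus of every component of $\widetilde C$.

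**Notation 5.1.3.** Let $a$ run through the pairs $(i,j)$ with $1\le j\le\nu$, and put $m_a=m_i$. Set
$$Y=\prod_aV,\qquad n=\dim Y,\qquad \mathcal W=\boxtimes_a\,\Lambda^{m_a}W .$$
Then $\mathcal W$ is a module over the Weyl algebra $\mathsf A=O_1\langle v,\hbar\partial_v\rangle$ of $Y$.

Let $\Gamma_b\subset T^*Y(\mathbb C)$ be the set of points $(v_a,m_a\operatorname{ev}_{y_a})_a$ satisfying two conditions. The $y_a$ are distinct. For $a=(i,j)$, the graph of $-df_{v_a}$ meets $\Sigma_i$ transversally at a smooth point $\tilde y_a$ of $\Sigma_C$ over $y_a$.

The manifold $\Gamma_b$ is étale over $Y$, and $(\tilde y_a)_a\colon\Gamma_b\to\prod_a\widetilde C$ is a submersion. Near each of its points, $\Gamma_b$ is the whole spectral variety of $\mathcal W$ over $b$. Let $\Gamma$ be the image of $\Gamma_b$ in the scheme $T^*Y_{k_1}$. We use the support $\operatorname{SS}$ and the *negligible* modules of Appendix A, relative to $\Gamma$.

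**Lemma 5.1.4.** *The generic fibre of $\mathcal W$ has a coherent $\mathcal O_{\bar S'}\otimes\mathsf A$-lattice $\mathcal N'$ with the following property. If $(z,w)$ is a complex point of $\operatorname{SS}(\mathcal N')$ with $w\in\Gamma_b$, then $z$ maps into $h^{-1}(b)\subset S_0$.*

*Proof.* Let $M=\mathsf D/\mathsf DP$ over $\bar S'$, and let $\mathcal N'$ be the image of $\boxtimes_a\Lambda^{m_a}W(M)$. By integration by parts, $W(M)^{\otimes m}$ is generated over $\mathcal O_{\bar S'}\otimes\mathcal O(V)$ by $\Omega^1(C)^{\otimes m}\otimes u^{\otimes m}$. On these elements $g\in V$ acts as multiplication by $\sum g(y_i)$, and $\mathcal O(C^m)$ is finite over the algebra generated by such functions. So $\mathcal N'$ is coherent.

The fibre of $W(M)$ at $(z,v)$ is the quotient of $\Omega^1(C)$ by the function $P_z(-df_v)$. Its $m$-th exterior power has $m\operatorname{ev}_y$ in its support only if this function vanishes to order at least $m$ at $y$. By transversality and the choice of $\nu$, it follows that $P_z$ vanishes to order at least $m_i$ along every $\Sigma_i$.

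So $P_z$ has degree exactly $r$ and is proportional to $b|_C$ over the generic point of $C$. Choose a discrete valuation ring centred at $z$ and dominating the generic point of $\bar S'$. The first $r$ derivatives of $u$, starting with $u$ itself, span a stable lattice whose reduction has characteristic polynomial $b|_C$. We conclude by Lemma 4.2.4. ∎

### 5.2. Vanishing on the Hitchin fibre

For $w\in\Gamma_b$ over $v\in Y$, let $\mathcal W_w$ be the generalized eigenspace at $w$ of the fibre $\mathcal W_v$ on $\mathcal S^{(l)}$.

**Proposition 5.2.1.** *Let $\mathcal U$ be a tensor product of fibres of $\mathcal E$ and $\mathcal F$ at complex points, and of copies of $(\det\mathcal E_{c_0})^{-1}$ and $\mathcal F_{c_0}^\vee$. The set of $w\in\Gamma_b$ such that $H^*(\mathcal S^{(l)},\mathcal U\otimes\mathcal W_w)\neq0$ for some $l$ is contained in a countable union of submanifolds of codimension $\dim B$.*

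*Proof.* Fix $l$, and let $\Pi$ and $J$ be as in Proposition 4.4.1. Suppose the cohomology is nonzero at $w$. Replace the exterior powers in $\mathcal W_w$ by tensor powers, and decompose the fibres in $\mathcal U$ according to the points of $\Sigma$ and $\Sigma_C$. We find a sheaf $\mathcal U'$ with a nonzero cohomology group $G$, which is finite dimensional because $h$ is proper.

Up to an equivariant factor, $\mathcal U'$ is a tensor product of modules over Artin local rings of the thickened spectral varieties. The factors coming from $\mathcal W_w$ are supported at the $\tilde y_a$, with $m_a$ factors at $\tilde y_a$. Let $R$ be the tensor product of all these Artin rings. The universal line bundles define an invertible $R\otimes\mathcal O_\Pi$-module $\mathcal L_R$, and the action of $\Pi$ pulls $\mathcal U'$ back to $\mathcal U'\otimes_R\mathcal L_R$. Therefore
$$G\otimes\mathcal O_\Pi\simeq G\otimes_R\mathcal L_R .$$
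Taking determinants, we see that $\mathcal L_R\otimes_R\mathbb C$ is torsion in $\operatorname{Pic}(\Pi)$.

This line bundle is $\mathcal L_0\otimes\bigotimes_a\mathcal L_{\tilde y_a}^{m_a}$. Here $\mathcal L_{\tilde y}$ is the universal bundle at $\tilde y$, and $\mathcal L_0$ belongs to a finite set independent of $w$. If $w$ and $w'$ give the same $\mathcal L_0$, the divisor $\sum m_a(\tilde y_a-\tilde y_a')$ defines a point of $J^\vee$ whose pull-back to $\Pi$ is torsion. As $\Pi\to J$ is onto, there are only countably many such points. So our set lies in countably many fibres of the Abel–Jacobi map $\Gamma_b\to J^\vee$.

The invariant forms on $J^\vee$ pull back to $\sum_a m_a\,\tilde y_a^*\alpha$, where $\alpha$ runs through the holomorphic forms in $H_1(J,\mathbb C)\subset H^1(\widetilde C,\mathbb C)$. There are at least $\dim B$ independent such $\alpha$, by Lemma 4.3.2 and Proposition 4.4.1. By the choice of $\nu$, no nonzero $\alpha$ vanishes at all the $\tilde y_a$. The Abel–Jacobi map thus has rank at least $\dim B$ everywhere. ∎

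### 5.3. Universal kernels

Choose $N$ larger than $\dim H^1_{\mathrm{dR}}(C,E'\otimes E''^\vee)$ for all admissible $E'$ and $E''$ with the same $\hbar$. This is possible since ranks and pole orders are bounded. Let $(x_1,\dots,x_r)$ be the generic point of $X^r$. On $\mathcal S\times\bar C^N$, put
$$\mathcal V=\mathcal E_{x_1}\otimes\dots\otimes\mathcal E_{x_r}\otimes(\det\mathcal E_{c_0})^{-1}\otimes\mathcal F^{\boxtimes N}\otimes(\mathcal F_{c_0}^\vee)^{\otimes(N+\sum m_a)} .$$
The factors other than $\mathcal E_{x_1}$ and $\mathcal F^{\boxtimes N}$ only serve to make scalar automorphisms act trivially on $\mathcal V\otimes\mathcal W$. The sheaf $\mathcal V$ is torsion-free, since $\mathcal E^{\boxtimes r}$ is a flat family of torsion-free sheaves on $X^r$. Put
$$\mathcal G=R\Gamma\big(\mathcal S[1/\hbar],\,\mathcal V\otimes\mathcal W\big).$$
It is a bounded complex of quasi-coherent $\mathcal D$-modules on $X\times C^N\times Y$ over the field $k(x_2,\dots,x_r)(\hbar)$, localized at the generic point of $X$.

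**Proposition 5.3.1.** *Let $\eta$ be a point of the scheme $C^N_{k_1(\hbar)}$, and let $\mathcal G_\eta$ be the derived fibre. Each $H^i(\mathcal G_\eta)$ contains a holonomic $\mathsf A\otimes k(\eta)$-submodule with negligible quotient.*

*Proof.* Let $Z$ be a regular projective $O_1$-scheme with function field $k(\eta)$ and with a map to $\bar C^N$ extending $\eta$. Let $\mathcal N$ be the direct image of $\mathcal V\otimes\mathcal W$ on $S\times Z$. Extend it to a torsion-free coherent $\mathcal O\otimes\mathsf A$-module $\bar{\mathcal N}$ on $\bar S\times Z$. Locally, $\bar{\mathcal N}$ embeds in a finite sum of copies of the direct image of $\mathcal N'\boxtimes\mathcal O_Z$. By Lemmas 5.1.4 and A.1.1, the part of $\operatorname{SS}(\bar{\mathcal N})$ over $\Gamma_b$ lies over $h^{-1}(b)$.

Let $q\colon\bar S\times Z\to Z$ be the projection and put $G=R^iq_*\bar{\mathcal N}$. The local cohomology sheaves of $\bar{\mathcal N}$ along $\bar S\setminus S$ are colimits of modules $\mathcal Ext(\mathcal O/\mathcal I^l,\bar{\mathcal N})$, where $\mathcal I$ is the ideal of the boundary. The supports $\operatorname{SS}$ of these modules avoid $\Gamma$. So the map
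$$G\otimes k(\eta)\to H^i(\mathcal G_\eta)$$
has negligible kernel and cokernel. By Lemma A.2.1, it remains to prove the following. For complex points $z\in Z_0$ and $w\in\Gamma_b$, the fibre of $\operatorname{SS}(G)$ over $z$ has dimension at most $n$ at $w$.

The sheaf $G/\hbar$ embeds in $R^iq_*(\bar{\mathcal N}/\hbar)$. Over a neighbourhood of $(z,w)$, the support of $\bar{\mathcal N}/\hbar$ is proper and avoids the boundary of $S$. There, $\operatorname{SS}(G)$ is contained in the image of
$$\Xi=\operatorname{Supp}Rh_*(\mathcal N/\hbar)\subset h(S_0)\times Z_0\times T^*Y,$$
and the only possible point of $\Xi$ over $(z,w)$ is $(b,z,w)$.

The sheaf $\mathcal N/\hbar$ is flat over $Z_0\times Y$. By base change and the theorem on formal functions, a point $w'\in\Gamma_b$ with $(b,z,w')\in\Xi$ belongs to the set of Proposition 5.2.1, for $\mathcal U=\mathcal V_z$. So the fibre of $\Xi$ over $(b,z)$ has dimension at most $n-\dim B$ at $w$. Since $h(S_0)$ coincides with $B$ near $b$, the fibre over $z$ has dimension at most $n$ there. ∎

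For $\rho\in\mathbb C$ transcendental over $k$, let $\mathcal S_\rho$ be the complex fibre of $\mathcal S_X$ at $\hbar=1/\rho$. The generic points of its components lie over $s$. The group $\operatorname{Aut}(\mathbb C/k)$ acts transitively on the components of all the $\mathcal S_\rho$.

**Definition 5.3.2.** A kernel $K$ is *universal* for a component $\mathcal S'$ of $\mathcal S_\rho$ if it produces a complex point of $\mathcal S'$ which is generic over a countable field of definition of $K$ and $\mathcal S'$. By conjugation, it then produces all such points.

**Theorem 5.3.3.** *There exists a universal kernel.*

*Proof.* Let $\mathbb L$ be an algebraic closure of the residue field of $s$, and let $E_s$ be the corresponding flat bundle. For a module $M$ of the same kind as $\mathcal G$, put
$$\Theta(M)=R\Gamma_{\mathrm{dR}}\big(C^N,\ M_{\mathbb L}\otimes(E_s^\vee|_C)^{\boxtimes N}\big),$$
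where scalars are extended from $k(\hbar)$ to $\mathbb L$ and we localize at the generic point of $X^r_{\mathbb L}$.

*Step 1: the cohomology of $\Theta(\mathcal G)$ contains $E_s\otimes\mathcal W_s$.* On $\mathcal S_{\mathbb L}$, put $\mathcal Q=R\Gamma_{\mathrm{dR}}(C,\mathcal F\otimes E_s^\vee)$. Then $\Theta(\mathcal G)$ is obtained from $\mathcal G$ by replacing $\mathcal F^{\boxtimes N}$ with $\mathcal Q^{\otimes N}$. Consider the direct summand $\mathcal P=\operatorname{Sym}^N\mathcal Q$.

Near the closed point $E_s$, every point $E'$ is admissible and $\mathcal F$ is its restriction. If $E'\ne E_s$, then $H^0(\mathcal Q_{E'})=0$ by Lemma 2.1.2 and the uniqueness of the lattice. Hence
$$\mathcal P_{E'}=\Lambda^NH^1(\mathcal Q_{E'})[-N]=0 .$$
At $E_s$ the fibre of $\mathcal P$ is nonzero, since $H^0(\mathcal Q_{E_s})\neq0$.

A complex on a noetherian scheme vanishes if all its derived fibres do. So $\mathcal P$ has a nonzero direct summand supported at $E_s$. One of its cohomology sheaves contains a skyscraper sheaf, which gives the claim.

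*Step 2: $E_s\otimes\mathcal W_s$ is not negligible.* Take an affine chart of $\mathcal S$ through a point over $b$. The sections of $\mathcal W$ on this chart embed in a sum of copies of $\mathcal W_s$. They surject onto the fibre at that point, whose spectral variety contains $\Gamma_b$.

*Step 3: dévissage.* Filter $\mathcal G$ by the dimension of supports in $C^N_{k_1(\hbar)}$. By Kashiwara's equivalence, the graded pieces are sums of shifts of the $\mathcal D$-module direct images $i_{\eta*}\mathcal G_\eta$.

Choose $G_\eta\subset H^i(\mathcal G_\eta)$ as in Proposition 5.3.1, of minimal length. A derivation of $k(\eta)$ over $k(x_2,\dots,x_r)(\hbar)$ induces an $\mathsf A\otimes k(\eta)$-linear map $G_\eta\to H^i(\mathcal G_\eta)/G_\eta$. This map is zero by minimality. So $G_\eta$ is stable under these derivations. They raise the Bernstein degree by a bounded amount, and therefore $i_{\eta*}G_\eta$ is a union of holonomic modules on $X\times C^N\times Y$.

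The functor $\Theta\circ i_{\eta*}$ is computed by an $\mathsf A$-linear de Rham complex, so it preserves negligibility. By Steps 1 and 2, some nonzero subquotient of $E_s\otimes\mathcal W_s$ is thus a subquotient of the cohomology of $\Theta(K)$, for a holonomic module $K$ on $X\times C^N\times Y$.

Such a subquotient is a nonzero flat bundle along $Y$, and is $E_s$-isotypic along $X$. So the restriction of $K$ to the generic point of $Y$ produces $E_s$. It is defined over $k(X^{r-1}\times Y)(\hbar)$, which is algebraically independent from $\mathbb L$ over $k(\hbar)$. Embed these fields in $\mathbb C$ and take a constituent. ∎

## 6. Minimal kernels

### 6.1. Rigidity

**Lemma 6.1.1.** *A kernel which is universal for $\mathcal S'$ produces every simple admissible complex point of $\mathcal S'$.*

*Proof.* Choose an arc $\operatorname{Spec}\mathfrak o\to\mathcal S'$ through the given point, whose generic point is generic over a countable field of definition of the kernel and of $\mathcal S'$. By Lemma 4.1.3, its restriction to $\bar C$ splits formally at each puncture into exponential twists of logarithmic connections. Their residue eigenvalues lie in $[0,1)$, so they can be put in constant triangular form over $\mathfrak o[[z]]$. The family therefore has a formal type, and Lemma 3.2.2-(2) applies. ∎

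Call a universal kernel *minimal* if its size is minimal among all universal kernels, for all $\rho$ and all components.

**Proposition 6.1.2.** *Let $K$ be a minimal kernel for a component $\mathcal S'$ of $\mathcal S_\rho$. Let $Z$ be a smooth dense open subset of its support on which it is a flat bundle. If $Z$ is defined over a countable algebraically closed field $k'\supset k(\rho)$, then so is $K$.*

*Proof.* Suppose not. Enlarging $k'$, we may assume that $K$ is defined over the function field of a smooth projective curve $U$ over $k'$, but not over $k'$.

We claim that at some point of $U(k')$ the reduction of $K$ has smaller generic rank along $Z$. Otherwise, by Recollection 3.1.1, $K$ extends to a vector bundle $\mathcal K$ on the projective curve $U_{k'(Z)}$, with an action of the derivations of $k'(Z)$ over $k'$. For $\mathcal L$ sufficiently ample on $U$, the space $H^0(U_{k'(Z)},\mathcal K\otimes\mathcal L)$ is a finite dimensional differential module over $k'(Z)$ which generates $\mathcal K\otimes\mathcal L$. Then $K$ is a constituent of a module defined over $k'$. So it is defined over $k'$, a contradiction.

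Completing at such a point gives an embedding $k'(U)\subset L=\mathbb C((\pi))$. Inside $L$, the fields $k'(U)$ and $\mathbb C$ are algebraically independent over $k'$. Hence $K_L$ produces every complex point $E'$ of $\mathcal S'$ generic over $k'$.

Apply Lemma 3.2.2-(1) to the constant families $E'$. They are all produced by members of one finite set of kernels, each of smaller size than $K$. Taking $E'$ generic over a field of definition of this set, we get a smaller universal kernel. This contradicts minimality. ∎

### 6.2. Proof of the main theorems

**Theorem 6.2.1.** *Let $\dim X\geq2$ and $D\neq\emptyset$. Every simple good flat bundle $E$ on $X$ is produced, for a suitable curve $\bar C$, by a kernel belonging to $\mathscr E$.*

*Proof.* The statement is invariant under the symmetries of Recollection 2.2.1. By Lemma 2.2.3 we may thus place ourselves in the setting of §4, and it suffices to treat the point $T_\tau E$ of $\mathcal S_\tau$.

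By Theorem 5.3.3 there is a minimal kernel. Conjugating it, we get minimal kernels $K_1,\dots,K_l$, one for each component of $\mathcal S_\tau$. By Lemma 6.1.1, every simple admissible complex point of $\mathcal S_\tau$ is produced by one of them. It remains to show that they lie in $\mathscr E$.

Let $k'\ni\tau$ be a countable algebraically closed extension of $k$ over which the $K_i$ are defined. Let $\sigma>0$ be transcendental over $k'$. Choose a point $E'$ in a component of $\mathcal S_{\sigma\tau}$, generic over a field of definition of this component and of all the $T_\sigma K_i$. By Observation 4.2.2, $T_{1/\sigma}E'$ is a simple admissible point of $\mathcal S_\tau$. So it is produced by some $K_i$, and $T_\sigma K_i$ produces $E'$.

Thus $T_\sigma K_i$ is universal. It has the same size and support as $K_i$, and it is a flat bundle on the same open subset. By Proposition 6.1.2, it is defined over $\overline{k'(\sigma)}$.

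Some index $i$ occurs for uncountably many $\sigma$. By Proposition 2.3.1, the flat bundle underlying this $K_i$ lies in $\mathscr E$, and so does $K_i$. The other kernels are conjugate to it, so they lie in $\mathscr E$ as well. ∎

**Corollary 6.2.2.** *Every algebraic holonomic $\mathcal D$-module belongs to $\mathscr C$.*

*Proof.* A flat bundle $F$ on a curve is generically a direct summand of $f^*f_*F$, where $f$ is a nonconstant function. So $\mathscr C$ contains every holonomic module on a curve.

By Recollection 2.1.1, a simple holonomic module is a constituent of the direct image of a simple good flat bundle $E$ on some $X=\bar X\setminus D$. If $D=\emptyset$, then $E$ is regular. If $\dim X\le1$, we have just seen that $E\in\mathscr C$. Otherwise Theorem 6.2.1 builds $E$ from an object of $\mathscr E\subset\mathscr C$ and a flat bundle on a curve. ∎

## Appendix A. Negligible modules

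Let $\mathsf A=O_1\langle v,\hbar\partial_v\rangle$ be the Weyl algebra of an affine space $Y$ of dimension $n$, so that $\mathsf A/\hbar=\mathcal O(T^*Y)$. Let $\Gamma$ be any set of points of the scheme $T^*Y$.

### A.1. Supports

Let $T$ be an $O_1$-scheme of finite type and $M$ a coherent $\mathcal O_T\otimes\mathsf A$-module. Put
$$\operatorname{SS}(M)=\operatorname{Supp}(M/\hbar M)\subset T_0\times T^*Y .$$

**Lemma A.1.1.**

1. *For $M'\subset M$, we have $\operatorname{SS}(M)=\operatorname{SS}(M')\cup\operatorname{SS}(M/M')$.*
2. *If $q\colon T\to T'$ is projective, then $R^iq_*M$ is coherent and $\operatorname{SS}(R^iq_*M)$ lies in the image of $\operatorname{SS}(M)$.*

*Proof.* In (1), only $\operatorname{SS}(M')\subset\operatorname{SS}(M)$ needs an argument. By the Artin–Rees lemma for the central element $\hbar$, the module $M'/\hbar$ is a subquotient of some $M/\hbar^l$.

In (2), coherence follows from resolutions by sums of modules $\mathcal O(-l)\otimes\mathsf A$. The module $(R^iq_*M)/\hbar$ embeds in a hypercohomology sheaf of $M\xrightarrow{\hbar}M$. By (1), the cohomology sheaves of this complex are supported on $\operatorname{SS}(M)$. ∎

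**Definition A.1.2.** An $\mathsf A$-module is *negligible* if $\operatorname{SS}(M)\cap\Gamma=\emptyset$ for each of its finitely generated submodules $M$.

Negligible modules are stable under subquotients, extensions and colimits. Suppose that $T$ is projective and that $\operatorname{SS}(M)$ has no point over $\Gamma$. Then the sections of $M$ on the complement of an ample divisor $H$ form a colimit of the modules $H^0(T,M(lH))$, so they are negligible. It follows that the stalks of $M$, and its cohomology on any open subset, are negligible.

### A.2. Extracting a holonomic submodule

**Lemma A.2.1.** *Let $Z$ be an integral regular scheme, projective and flat over $O_1$. Let $G$ be a coherent $\mathcal O_Z\otimes\mathsf A$-module such that $\operatorname{SS}(G)$ has codimension at least $n$ in $Z_0\times T^*Y$ at every point over $\Gamma$. Then the quotient of $G\otimes k(Z)$ by its largest holonomic submodule is negligible.*

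*Proof.* We may assume that $G$ has no $\hbar$-torsion. Let $G'\subset G$ be the preimage of the largest holonomic submodule. It suffices to show that $\operatorname{SS}(G/G')$ has no point over $\Gamma$.

Work on an affine open subset $U\subset Z$. The ring $\mathsf B=\mathcal O(U)\otimes\mathsf A$ is noetherian of finite global dimension. The biduality spectral sequence gives a finite decreasing filtration $F^\bullet$ of $G$ such that $F^i/F^{i+1}$ is a subquotient of
$$\operatorname{Ext}^i_{\mathsf B}\big(\operatorname{Ext}^i_{\mathsf B}(G,\mathsf B),\mathsf B\big).$$
For $i\ge n$, this module becomes holonomic over $k(Z)$. So $F^n\subset G'$.

For $i<n$, the module $\operatorname{Ext}^i_{\mathsf B}(G,\mathsf B)/\hbar$ embeds in $\operatorname{Ext}^i_{\mathsf B/\hbar}(G/\hbar,\mathsf B/\hbar)$. The latter vanishes at the points over $\Gamma$, because $\mathsf B/\hbar$ is a commutative Cohen–Macaulay ring. Taking $\operatorname{Ext}$ does not enlarge $\operatorname{SS}$, as one sees by derived reduction modulo $\hbar$. So $\operatorname{SS}(G/F^n)$ has no point over $\Gamma$. ∎
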